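\documentclass{amsart}
\usepackage{amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\KK{{\mathbb K}}
\def\O{{\mathcal O}}
\def\Oh{{\widehat{\mathcal O}}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cU{{\mathcal U}}
\def\e{{\varepsilon}}
\def\kbar{{\overline{k}}}
\def\Abar{{\overline{A}}}
\def\Bbar{{\overline{B}}}
\def\Xbar{{\overline{X}}}
\def\Ybar{{\overline{Y}}}
\def\Zbar{{\overline{Z}}}
\def\Qbar{{\overline{\Q}}}
\def\Xt{{\widetilde{X}}}
\def\Yt{{\widetilde{Y}}}
\def\et{{\mathrm{\acute{e}t}}}
\def\proet{{\mathrm{pro\acute{e}t}}}
\def\sm{{\mathrm{sm}}}
\def\dR{{\mathrm{dR}}}

\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Lie{\operatorname{Lie}}
\newcommand\Spec{\operatorname{Spec}}

\newtheorem{maintheorem}{Theorem}
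\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[The Hom-Conjecture for Subvarieties of Abelian Varieties]
{Zeros of One-Forms and the Anabelian Hom-Conjecture for
Subvarieties of Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}

Let $p$ be a prime number. This paper establishes a Hom-form of
Grothendieck's anabelian conjecture \cite{grothendieck}, formulated with
\'etale homotopy types, for all subvarieties of abelian varieties that are
preserved by no non-zero translation. The precise statement is
Theorem~\ref{main}. The same method extends the projective case of a theorem
of Schmidt and Stix \cite{schmidt-stix} from finitely generated fields to
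sub-$p$-adic fields, and from isomorphisms to dominant maps.

The model for such statements is Mochizuki's theorem \cite[Thm.~A]{mochizuki}.
It identifies the dominant morphisms from a smooth variety to a hyperbolic
curve with the classes of open homomorphisms between their fundamental groups
over $G_k$. The ground field $k$ may be any {\it sub-$p$-adic field}, that is,
any subfield of a finitely generated extension of $\Q_p$. In higher dimensions
the fundamental group is often too small to play this role, and Schmidt and
Stix proposed replacing it by the \'etale homotopy type $X_\et$.

Suppose that $X$ and $Y$ are projective and that $\dim Y = n$. We call a map
$\phi : X_\et \to Y_\et$ over $BG_k$ {\it dominant} if
$$
\phi^* : H^{2n}(\Ybar,\Q_p) \to H^{2n}(\Xbar,\Q_p)
$$
is non-zero. A morphism of varieties induces a dominant map exactly when it is
surjective. When $k$ is finite over $\Q_p$ and $X$ is smooth, the Hodge--Tate
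decomposition gives
\begin{equation}
\label{ht}
H^0(X,\Omega^1) = \big(H^1(\Xbar,\Q_p)\otimes C(1)\big)^{G_k},
\end{equation}
where $C$ is the completion of $\kbar$. So if $Y$ lies in an abelian variety
$A$, every $\omega\in H^0(A,\Omega^1)$ has a pullback
$\phi^*\omega \in H^0(X,\Omega^1)$.

Our main result is the following.

\begin{maintheorem}
\label{main}
Let $k$ be a finite extension of $\Q_p$ and $X$ a smooth projective variety
over $k$. Let $Y$ be a closed subvariety, possibly singular, of a torsor $A$
under an abelian variety over $k$. Suppose that $Y$ has trivial stabilizer.
Then for each dominant map $\phi : X_\et \to Y_\et$ there is a unique
surjective $k$-morphism $f : X \to Y$ such that $f^*\omega = \phi^*\omega$ for
all $\omega\in H^0(A,\Omega^1)$.
\end{maintheorem}

Thus $\phi \mapsto f$ is a retraction of the natural map from surjective
morphisms to dominant maps. For smooth $Y$ one can take $A$ to be the Albanese
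torsor, and uniqueness then shows that the retraction is compatible with
composition. Over finitely generated fields the statement does not involve
differential forms.

\begin{maintheorem}
\label{fingen}
Let $k$ be finitely generated over $\Q$, and let $X$, $Y$, $A$ and $\phi$ be as
in Theorem~\ref{main}. Suppose that $p$ does not split in the CM field of any
CM elliptic curve contained in $\Abar$. Then there is a unique surjective
$k$-morphism $f : X\to Y$ with $f^* = \phi^*$ on $H^1(\Abar,\Q_p)$.
\end{maintheorem}

When the coverings of $Y$ carry many one-forms, we recover the map on
fundamental groups. Say that a smooth projective variety $Y$ has {\it enough
one-forms} if there is a cofinal family of connected \'etale Galois coverings
of $\Ybar$ whose Albanese maps are birational onto subvarieties with trivial
stabilizer. Curves of genus at least $2$ have this property.

\begin{maintheorem}
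\label{pione}
Let $k$ be sub-$p$-adic and let $X$ and $Y$ be smooth projective varieties over
$k$. Suppose that $Y$ has enough one-forms. For each dominant
$\phi : X_\et \to Y_\et$ there is a unique dominant rational map
$X \dashrightarrow Y$ over $k$ that induces the same homomorphism
$\pi_1(X)\to\pi_1(Y)$ as $\phi$, up to conjugation by $\pi_1(\Ybar)$. If $Y$ is
also a $K(\pi,1)$, then surjective $k$-morphisms $X \to Y$ correspond
bijectively to homotopy classes of dominant maps.
\end{maintheorem}

\begin{maintheorem}
\label{products}
Let $k$ be sub-$p$-adic and $X$ a smooth projective variety over $k$. Let $Y$
be a closed subvariety of a product $Y_1\times\dots\times Y_s$ of smooth
projective curves of genus at least $2$ that maps onto each factor. For each
dominant $\phi : X_\et\to Y_\et$ there is a unique surjective $k$-morphism
$X \to Y$ that induces the same homomorphisms $\pi_1(X) \to \pi_1(Y_i)$ as
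$\phi$, up to conjugation by $\pi_1(\Ybar_i)$.
\end{maintheorem}

The closest earlier results are these. Schmidt and Stix
\cite[Thm.~1.2]{schmidt-stix} constructed a retraction for isomorphisms between
smooth, locally closed subvarieties of products of hyperbolic curves over
finitely generated fields. They use reduction to finite fields, and point out
that they could not treat sub-$p$-adic fields. Theorem~\ref{products} removes
that restriction for projective varieties. Carlson \cite{carlson}, building on
work of Hoshi \cite{hoshi}, recently proved a bijective Hom-form over
sub-$p$-adic fields when $Y$ is a proper hyperbolic polycurve. He too expresses
dominance through cohomology, by asking for injectivity on all coverings and at
all primes. Both results rest on Mochizuki's theorem, and so require maps to
hyperbolic curves. The varieties in Theorem~\ref{main} may have none. For
example, a smooth theta divisor of dimension at least $2$ has abelian
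fundamental group, so no \'etale covering of it maps onto a hyperbolic curve.
We do not use Mochizuki's theorem.

There are limits to what we prove. Some hypothesis on the stabilizer is
necessary, as $\widehat{\Z}^\times$ acts on the homotopy type of an abelian
variety. When the stabilizer $S$ is finite but non-trivial, we obtain only a
morphism onto $Y/S$. Also, as in \cite{schmidt-stix}, we do not claim that
$\phi$ is homotopic to $f$ unless $Y$ is a $K(\pi,1)$ as in
Theorem~\ref{pione}.

The principal tool is a description of the Galois action on cohomology with
coefficients in certain rank one local systems. A one-form $\theta$ determines
a lattice of Hodge--Tate periods $\lambda : T \hookrightarrow C(1)$ and a
covering $\Xt \to X$ with group $T$. In Section~\ref{fields} we construct a
field $K$ with a Galois action and a character $\chi : T \to K^\times$
satisfying $\log\chi = \tau\lambda$, where $\tau$ is a variable of large
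absolute value. Each $T$-torsor $P$ over $k$ gives a one-dimensional semilinear
representation $K(P)$. We prove two things:
\begin{enumerate}
\item distinct torsors give distinct representations once $|\tau|$ is large
(Proposition~\ref{separation});
\item after an extension of scalars, every constituent of the cohomology of
$\Xbar$ with coefficients in $\chi$ is $K(P)$, where $P$ is the fibre of $\Xt$
at a zero of $\theta$ (Corollary~\ref{constituents}).
\end{enumerate}
It follows that $\phi$ pairs each zero of a general form $\theta$ on $Y$ with a
zero of $\phi^*\theta$ that has the same Kummer class. In
Section~\ref{proof:main} we show that these pairs, as $\theta$ varies, fill out
the graph of $f$.

Several of the ideas have antecedents. Localizing twisted cohomology at the
zeros of a one-form goes back to Novikov and Witten; for its use on irregular
varieties see \cite{green-lazarsfeld,franecki-kapranov}. Statement (2)
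resembles Laumon's principle of stationary phase \cite{laumon}. The computation
on toric towers in Section~\ref{proof:local} is the rank one case of the one
underlying the $p$-adic Simpson correspondence \cite{faltings:simpson,heuer},
whose possible use in anabelian geometry was raised by Wang \cite{wang}. Spaces
of characters with prescribed logarithm appear in
\cite{schneider-teitelbaum,fargues}. The function $c$ in the proof of (1) is a
form of Fontaine's integral \cite{fontaine}, which is used to distinguish
points of abelian varieties in \cite{imz,hmw}.

Two appendices supply proofs of known facts about Gauss maps and Kummer
classes in the form in which we need them.
\bigskip

\noindent{\it Conventions.}
Fields have characteristic zero and varieties are geometrically integral. A bar
denotes base change to $\kbar$, and $X^\sm$ is the smooth locus of $X$.
Fundamental groups and homotopy types are profinite. The stabilizer of
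$Y\subseteq A$ is the group of translations of $\Abar$ that preserve $\Ybar$.

Except in Paragraph~\ref{cohomological} and Section~\ref{other}, the field $k$
is finite over $\Q_p$ and $G = G_k$. We write $\e$ for the cyclotomic character
and fix a generator of $\Z_p(1)$. Thus $C(1)$ is $C$ with $\sigma$ acting by
$a \mapsto \e(\sigma)\sigma(a)$. To {\it enlarge} $k$ is to replace it by a
finite extension.

\section{Preliminaries on Torsors and Homotopy Types}

\subsection{Results from $p$-adic Hodge theory}
\label{hodge}
A {\it chart} on a smooth affinoid $W$ is a map $(u_1,\dots,u_d)$ to the
affinoid torus that is a composite of rational embeddings and finite \'etale
maps. Charts exist locally \cite[Lem.~5.2]{scholze}. Extracting all $p$-power
roots of the $u_i$ gives a torsor $W_\infty \to W$ under $\Gamma = \Z_p(1)^d$.
We write $\Oh$ for the completed structure sheaf of the pro-\'etale site, and
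use the following results.

\begin{enumerate}
\item[(H1)] One has $C^G = k$, and $H^0(G,C(j)) = H^1(G,C(j)) = 0$ for
$j \neq 0$ \cite{tate}. A complete non-archimedean field is the fixed field of
its absolute Galois group acting on its completed algebraic closure \cite{ax}.
\item[(H2)] If $W$ is a smooth rigid space over $k$, then
$H^0(W_\proet,\Oh(1)) = 0$ and $H^1(W_\proet,\Oh(1)) = H^0(W,\Omega^1)$. The
Kummer class of a unit $u$ corresponds to $d\log u$
(\cite[Cor.~6.19]{scholze}, \cite[Lem.~3.24]{scholze:survey}). For proper $W$
this identification induces the isomorphism (\ref{ht})
\cite[\S3]{scholze:survey}.
\item[(H3)] Let $W$ be an affinoid with a chart over a complete algebraically
closed extension $\KK$ of $\Q_p$. Then $W_\infty$ and its pro-finite \'etale
coverings are affinoid perfectoid. On these, $\Oh$ is acyclic, and its sections
are the uniform limits of functions of finite level. Moreover $\Oh(W_\infty)$
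is the completed direct sum of the $\O(W)u^\mu$, where
$\mu \in (\Z[1/p]\cap[0,1))^d$ \cite[\S\S4--5]{scholze}.
\item[(H4)] If $W$ is proper over $\KK$, and possibly singular, then
$H^i(W,\mathbb{F}_p)\otimes\O_\KK/p \to H^i(W,\O^+/p)$ is an almost isomorphism
\cite[Thm.~3.17]{scholze:survey}.
\end{enumerate}

\subsection{The one-form of a torsor}
A {\it period lattice} is a free $\Z_p$-module $T$ of finite rank with a
continuous action of $G$, together with an injective, equivariant,
$\Z_p$-linear map $\lambda : T \to C(1)$. A $T$-torsor $\Xt \to X$ is a
compatible system of torsors under the $T/p^m$. Pushing it out along $\lambda$
gives a class in $H^1(X^\sm_\proet,\Oh(1))$, and so, by (H2), a one-form
$\theta$ on $X^\sm$. We call this {\it the form of $\Xt$}. Its formation
commutes with pullback. By (H1), it is unchanged when $\Xt$ is twisted by a
torsor over $k$.

\begin{lemma}
\label{constant}
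Let $Z \subseteq X^\sm$ be a proper, reduced, geometrically connected subscheme
at whose points $\theta$ vanishes. Then $\Xt|_Z \cong Z \times P_Z$ for a
$T$-torsor $P_Z$ over $k$.
\end{lemma}

\begin{proof}
Choose a proper hypercovering $Z_\bullet \to Z$ by smooth proper $k$-schemes.
The kernel $N$ of $H^1(\Zbar,\Q_p) \to H^1(\Zbar_0,\Q_p)$ is a subquotient of
the permutation module $H^0(\Zbar_1,\Q_p)$. So $(N\otimes C(1))^G = 0$ by (H1).
Let $\xi : \pi_1(\Zbar) \to T$ be the monodromy of $\Xt$. Then $\lambda\xi$ is
an invariant element of $H^1(\Zbar,\Q_p)\otimes C(1)$. Under (\ref{ht}), its
pullback to $Z_0$ is the pullback of $\theta$, which is zero. Hence
$\lambda\xi = 0$, and $\xi = 0$ because $\lambda$ is injective. Take $P_Z$ to
be the set of sections of $\Xt$ over $\Zbar$.
\end{proof}

\subsection{Cohomological morphisms}
\label{cohomological}
Here $k$ is arbitrary. We need only part of the structure of a map of homotopy
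types.

\begin{definition}
A {\it cohomological morphism} $\phi$ from $X$ to $Y$ consists of a continuous
homomorphism $\pi_1(X) \to \pi_1(Y)$ over $G_k$ and, for each finite
$\pi_1(\Ybar)$-module $M$ of $p$-power order, a homomorphism
$$
\phi^* : H^\bullet(\Ybar,M) \to H^\bullet(\Xbar,M).
$$
These are required to be natural in $M$, to respect cup products, and to
commute with conjugation by the elements of $\pi_1(X)$.
\end{definition}

The last condition implies that $\phi^*$ is $G_k$-equivariant when $M$ is a
$\pi_1(Y)$-module. Passing to direct limits defines $\phi^*$ for discrete
$p$-primary torsion modules. Dominance is defined as before.

A map $X_\et \to Y_\et$ over $BG_k$ gives a cohomological morphism, and we
prove the existence and uniqueness statements of the introduction for these.
They can be composed. By Shapiro's lemma, $\phi$ induces a cohomological
morphism, over a finite extension of $k$, to any connected \'etale covering
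$Y'$ of $\Ybar$ from each component of the corresponding covering of $\Xbar$.
It is dominant if $\phi$ is, since $H^{2n}(Y',\Q_p)$ comes from $\Ybar$ and
pullback to a finite covering is injective on rational cohomology.

\section{Period Fields}
\label{fields}

Fix a period lattice $(T,\lambda)$ and a number $r \in p^{\Z}$.

\subsection{Construction}
Let $K_0$ be the completion of $C(\tau)$ for the Gauss norm with $|\tau| = r$.
Extend the action of $G$ on $C$ to a continuous isometric action on $K_0$ by
$$
\sigma(\tau) = \e(\sigma)\tau.
$$
Then $t \mapsto \tau\lambda(t)$ is an equivariant map $T \to K_0$. Choose $m_0$
so that $|\tau\lambda(t)| \le |p|^2$ for $t \in p^{m_0}T$. The homomorphism
$\exp(\tau\lambda) : p^{m_0}T \to K_0^\times$ defines a finite \'etale
$K_0$-algebra
$$
K_0 \otimes_{\Z[p^{m_0}T]} \Z[T]
$$
on which $G$ acts continuously. Let $K$ be one of its factor fields and $G_r$
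the open subgroup of $G$ that preserves this factor. We call $K$ a {\it period
field of radius $r$}. It carries a continuous $G_r$-equivariant character
$\chi : T \to K^\times$. The values of $\chi$ are principal units, they span
$K$ over $K_0$, and $\log\chi = \tau\lambda$.

The derivation $\partial = d/d\tau$ of $K_0$ extends uniquely to $K$, and
\begin{equation}
\label{derivation}
\partial\circ\sigma = \e(\sigma)\,\sigma\circ\partial, \qquad
\partial\chi(t) = \lambda(t)\chi(t).
\end{equation}

A rational function has a Laurent expansion on some annulus $r' < |\tau| < r$.
By continuity, each $h \in K_0$ has coefficients $h_j \in C$, $j \in \Z$, with
$|h| = \sup |h_j| r^j$. In particular,
\begin{equation}
\label{bound}
|\partial h| \le |h|/r \qquad (h \in K_0).
\end{equation}

\begin{lemma}
\label{invariants}
If $G'$ is open in $G_r$, then $K^{G'} = C^{G'}$.
\end{lemma}

\begin{proof}
The coefficients of an invariant $h \in K_0$ satisfy
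$\e(\sigma)^j\sigma(h_j) = h_j$. By (H1), $h = h_0 \in C^{G'}$. The minimal
polynomial over $K_0$ of an invariant element of $K$ has invariant
coefficients. Such an element is therefore algebraic over $k$, and lies in $C$.
\end{proof}

\subsection{The representation attached to a torsor}
For a $T$-torsor $P$ over $k$, viewed as a set with compatible actions of $T$
and $G$, put
$$
K(P) = \{h : P \to K \ :\ h(z+t) = \chi(t)h(z) \text{ for all } t\in T\}.
$$
This is a line over $K$ on which $G_r$ acts by
$(\sigma h)(z) = \sigma(h(\sigma^{-1}z))$. Sums of torsors go to tensor
products.

\begin{proposition}
\label{separation}
Suppose that the torsors $P$ and $P'$ are not isomorphic. Then for all
sufficiently large $r$, the representations $K(P)$ and $K(P')$ of $G_r$ are not
isomorphic.
\end{proposition}

\begin{proof}
We may assume that $P'$ is trivial. By (H1), the pushout of $P$ along $\lambda$
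is trivial. That is, there is a function $c : P \to C$ with
$$
c(z+t) = c(z) + \lambda(t), \qquad c(\sigma z) = \e(\sigma)\sigma(c(z)).
$$
It is injective, so a zero of $c$ would be a fixed point of $G$ on $P$. There
is no such point, and $P$ is compact. Hence $|c| \ge \delta$ for some
$\delta > 0$ that does not depend on $r$.

Suppose that $h$ is a non-zero invariant element of $K(P)$. By
(\ref{derivation}), the element
$$
w = \partial h(z)/h(z) - c(z)
$$
is independent of $z$ and satisfies $w = \e(\sigma)\sigma(w)$. So $b = \tau w$
is invariant, and lies in $C$ by Lemma~\ref{invariants}. Choose $t_i \in T$
such that the $\chi(t_i)$ form a basis of $K$ over $K_0$. Fix $z$ and write
$h(z) = \sum f_i\chi(t_i)$ with $f_i\in K_0$. Comparing coefficients in
$\partial h(z) = (c(z) + b/\tau)h(z)$ gives
$$
\partial f_i = \big(c(z - t_i) + b/\tau\big)f_i.
$$
Some $f_i$ is non-zero. For this $i$, (\ref{bound}) gives
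$\delta \le |c(z-t_i) + b/\tau| \le 1/r$. So $h$ cannot exist when
$r > 1/\delta$.
\end{proof}

\section{Localization at the Zeros of a One-Form}
\label{localization}

Let $K$ be a period field, and enlarge $k$ so that $G = G_r$. Let $\KK$ be a
completed algebraic closure of $K$. Denote by $\cG$ the group of isometric
automorphisms of $\KK$ that extend the action of an element of $G$ on $K$. It
maps onto $G$, and the fixed field of the kernel is $K$ by (H1). Therefore
$\KK^\cG = k$. Also, the semilinear $\cG$-modules $\KK(P) = K(P)\otimes_K\KK$
and $\KK(P')$ are isomorphic only if $K(P)$ and $K(P')$ are. We shall not need
a topology on $\cG$.

\subsection{Twisted cohomology}
Let $\Xt$ be a $T$-torsor on a proper variety $X$. The functions on $\Xt$ with
values in $\O_K/p^m$ that transform by $\chi$ form a local system $L_m$ on $X$.
It corresponds to a discrete $\pi_1(X)$-module. Set
$$
H^i(X,\chi) = \big(\varprojlim_m H^i(\Xbar,L_m)\big)\otimes_{\O_K}\KK.
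$$
This is a semilinear $\cG$-module. After an embedding of $\kbar$ in the complex
numbers, a finite triangulation identifies it with the singular cohomology of a
rank one local system of $\KK$-vector spaces. In particular, it is finite
dimensional, and Poincar\'e duality holds when $X$ is smooth.

Let $\cL$ be the invertible $\Oh$-module on $X_{\KK,\proet}$ consisting of the
functions on $\Xt$ that transform by $\chi$.

\begin{lemma}
\label{comparison}
The natural map $H^i(X,\chi) \to H^i(X_{\KK,\proet},\cL)$ is an isomorphism. It
is compatible with the action of $\cG$, with cup products, and with pullback
along morphisms of varieties.
\end{lemma}

\begin{proof}
Let $\cL^+ \subset \cL$ be the sheaf of functions bounded by $1$. Choose $N$ so
that $\chi \equiv 1$ modulo $\varpi = p^{1/N}$. By (H4) and passage to the
limit, $R\Gamma(\Xbar,\Z_p)\otimes\O_\KK \to R\Gamma(\Oh^+)$ is an almost
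isomorphism, and so is its reduction modulo $\varpi$. Filter by the powers of
$\varpi$, so that the graded quotients have trivial monodromy. It follows that
$$
R\Gamma(\Xbar,L_m)\otimes_{\O_K}\O_\KK \to R\Gamma(X_{\KK,\proet},\cL^+/p^m)
$$
is an almost isomorphism. The left side is the reduction of a fixed perfect
complex. Take the derived limit over $m$ and invert $p$. The compatibilities
hold because the map is induced by maps of sheaves.
\end{proof}

\subsection{The local structure}
Let $\nu$ be the projection from $X_{\KK,\proet}$ to the analytic site of the
adic space $X_\KK$. Put $\cH^j = R^j\nu_*\cL$, and let $\theta$ be the form of
$\Xt$.

\begin{theorem}
\label{local}
The sheaves $\cH^j$ vanish on the part of $X^\sm$ where $\theta \neq 0$.
Suppose that $Z$ is a connected component of the zero locus of $\theta$ in
$X^\sm$ that is proper and geometrically connected. Then there are coherent
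sheaves $\cM_Z^j$ on $X$, supported on $Z$, and $\cG$-equivariant isomorphisms
$$
\cH^j \cong \KK(P_Z)\otimes_\KK (\cM^j_Z)_\KK
$$
on a neighbourhood of $Z$. Locally along $Z$, the sheaf $\cM_Z^j$ is isomorphic
to the $j$th cohomology sheaf of the Koszul complex
$(\Omega^\bullet_X,\theta\wedge)$.
\end{theorem}

We postpone the proof to Section~\ref{proof:local}.

\begin{corollary}
\label{constituents}
Suppose that $X$ is smooth and that the connected components of the zero locus
of $\theta$ are geometrically connected. Then each simple subquotient of the
$\cG$-module $H^n(X,\chi)$ is isomorphic to $\KK(P_Z)$, where $Z$ is a
connected component that has an irreducible component of codimension at most
$n$.
\end{corollary}

\begin{proof}
By the theorem and GAGA, the Leray spectral sequence of $\nu$ has
$$
E_2^{i,j} = \bigoplus_Z H^i(X,\cM^j_Z)\otimes_k\KK(P_Z).
$$
The summand indexed by $Z$ is a direct sum of copies of $\KK(P_Z)$. Over a
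regular local ring, the cohomology of a Koszul complex vanishes in degrees less
than the height of the ideal. So $\cM_Z^j = 0$ for all $j \le n$ if every
irreducible component of $Z$ has codimension greater than $n$.
\end{proof}

\subsection{Matching of zeros}
In the next statement no period field is fixed in advance. A zero of a one-form
is {\it non-degenerate} if it is a reduced isolated point of the zero scheme.

\begin{proposition}
\label{matching}
Let $X$ and $Y$ be projective varieties, with $X$ smooth and $\dim Y = n$. Let
$\phi$ be a dominant cohomological morphism from $X$ to $Y$. Let $\Yt$ be a
torsor on $Y$ under a period lattice, put $\Xt = \phi^*\Yt$, and denote their
forms by $\theta_Y$ and $\theta_X$. Suppose that $y \in Y^\sm(\kbar)$ is a
non-degenerate zero of $\theta_Y$. Then the zero locus of $\theta_X$ in $\Xbar$
has an irreducible component $D$ of codimension at most $n$ such that, for
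every $x \in D(\kbar)$, the fibres $\Xt_x$ and $\Yt_y$ are isomorphic over a
finite extension of $k$.
\end{proposition}

\begin{proof}
Enlarge $k$ so that $y$ is rational and the connected components $Z$ of the
zero locus of $\theta_X$ are geometrically connected. Put $P = \Yt_y$. There
are finitely many $Z$. By Proposition~\ref{separation}, we can choose a period
field such that $K(P_Z) \cong K(P)$ only if $P_Z \cong P$. Enlarge $k$ again so
that $G = G_r$.

By Theorem~\ref{local}, near $y$ the complex $R\nu_*\cL$ on $Y$ is the
skyscraper sheaf $\KK(P)$ placed in degree $n$. Hence the cohomology
$H^n_y(Y,\cL)$ with support in $y$ is $\KK(P)$. Let $u \in H^n(Y,\chi)$ be the
image of a generator. Replacing $\lambda$ by $-\lambda$, we obtain in the same
way a class $u' \in H^n(Y,\chi^{-1})$.

We claim that $u \cup u' \neq 0$. Let $\rho : Y' \to Y$ be a resolution that is
an isomorphism over $Y^\sm$. The zero locus of the form of $\rho^*\Yt$ is the
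disjoint union of $\{y\}$ and a closed set $Z'$. By Theorem~\ref{local},
$$
H^n(Y',\chi^{\pm1}) = H^n_y(Y',\cL^{\pm1}) \oplus H^n_{Z'}(Y',\cL^{\pm1}),
$$
and the first summands are the lines spanned by $\rho^*u$ and $\rho^*u'$.
Classes with disjoint supports have zero product. So Poincar\'e duality on $Y'$
forces $\rho^*u\cup\rho^*u' \neq 0$, which proves the claim.

The product $u\cup u'$ lies in the line $H^{2n}(\Ybar,\Q_p)\otimes\KK$, on
which $\phi^*$ is injective. Since $\phi^*$ is multiplicative,
$\phi^*u \neq 0$. Since it is equivariant, $\phi^*u$ spans a copy of $\KK(P)$
in $H^n(X,\chi)$. By Corollary~\ref{constituents}, $\KK(P) \cong \KK(P_Z)$ for
some $Z$ such that $\Zbar$ has an irreducible component $D$ of codimension at
most $n$. Then $P \cong P_Z$ by the choice of $K$.
\end{proof}

\section{Proof of Theorem~\ref{local}}
\label{proof:local}

\subsection{A computation on toric towers}
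We write $\gamma_1,\dots,\gamma_d$ for the coordinates on $\Gamma=\Z_p(1)^d$.

\begin{lemma}
\label{toric}
Let $W$ be an affinoid over $\KK$ with a chart. Let $\cL$ be an invertible
$\Oh$-module on $W_\proet$ that has a generator $e$ over $W_\infty$ with
$$
\gamma e = \exp\Big(\sum b_i\gamma_i\Big)e, \qquad b_i \in \O(W),\quad
|b_i| \le |p|^2.
$$
Then the cohomology of $\cL$ on $W_\proet$ is that of the complex
$$
\O(W)e\otimes\textstyle{\bigwedge^\bullet}\Hom(\Gamma,\Q_p),
$$
whose differential is exterior multiplication by $\sum b_i\gamma_i$. This
identification is compatible with restriction to rational subsets, and with
semilinear automorphisms of the data that act on $\Gamma$ by a scalar.
\end{lemma}

\begin{proof}
By (H3), the cohomology is the continuous cohomology of $\Gamma$ with
coefficients in $\Oh(W_\infty)e$. This is computed by the Koszul complex of the
operators $g_i - 1$, where $g_1,\dots,g_d$ is the standard basis of $\Gamma$.
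If $\mu_i \neq 0$, then $g_i - 1$ acts on $\O(W)u^\mu e$ as multiplication by
$\zeta\exp(b_i) - 1$, where $\zeta \neq 1$ is a $p$-power root of unity. As
$|\zeta - 1| \ge |p|$, this is a unit whose inverse has norm at most
$|p|^{-1}$. Group the summands with $\mu \neq 0$ according to the first
non-zero $\mu_i$. Each of the resulting completed sums is acyclic, so only
$\O(W)e$ contributes.

The Banach algebra $\cD = \Q_p\langle (g_1-1)/p^2,\dots,(g_d-1)/p^2\rangle$
acts on $\O(W)e$. Let $J_i$ be the ideal of $\cD$ generated by $g_i - 1$. The
Koszul complex of $\O(W)e$ is
$$
\Hom_\cD\Big(\bigotimes_i\,[J_i \to \cD],\ \O(W)e\Big).
$$
This description does not refer to generators, and so is compatible with the
automorphisms in the statement. The element $\log g_i$ also generates $J_i$,
and it acts on $\O(W)e$ as $b_i$. Using these generators gives the stated
complex.
\end{proof}

\subsection{A primitive of the form}
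Let $V \subset X^\sm$ be an affinoid over $k$ with a chart, and write
$\theta = \sum a_i\, d\log u_i$ on $V$. Put
$$
E = (\Xt\times_X V_\infty)_C, \qquad E_m = E/p^m(T\times\Gamma).
$$
By (H2), the pushout of $\Xt$ along $\lambda$ is isomorphic over $V$ to the
pushout of $V_\infty$ along $\sum a_i\gamma_i$. An isomorphism between them is
a function $F \in \Oh(E)$ that satisfies
\begin{equation}
\label{primitive}
F(z + t + \gamma) = F(z) + \lambda(t) - \sum a_i\gamma_i, \qquad
F(\sigma z) = \e(\sigma)\sigma(F(z)).
\end{equation}

\subsection{Away from the zeros}
By (H3), for large $m$ there is $F' \in \O(E_m)$ with
$|\tau(F - F')| \le |p|^2$. We may also assume that $m \ge m_0$ and
$|\tau p^m a_i| \le |p|^2$. The functions $u_i^{1/p^m}$ form a chart on $E_m$,
whose tower is $E/p^mT$. The function $\exp(\tau(F - F'))$ transforms by $\chi$
under $p^mT$, so it defines a generator of $\cL$ over this tower. It satisfies
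the hypothesis of Lemma~\ref{toric} with $b_i = -\tau p^m a_i$.

Let $W \subseteq V_\KK$ be a rational subset on which $\theta$ has no zero. The
$b_i$ generate the unit ideal on its inverse image in $E_{m,\KK}$, so all
cohomology groups of $\cL$ vanish there. Taking invariants under the finite
covering group, we find that they vanish on $W$. This proves the first
assertion of the theorem.

\subsection{Near the zeros}
Twisting $\Xt$ by the inverse of $P_Z$ leaves $\theta$ unchanged and tensors
$\cL$ with the inverse of $\KK(P_Z)$. So we may assume, by
Lemma~\ref{constant}, that $\Xt$ has a section $s$ over $Z$, defined over $k$.
Let $E_Z \subseteq E$ be the inverse image of $s(Z\cap V)$.

We first show that $F$ vanishes on $E_Z$. Let $x \in (Z\cap V)(k')$, where $k'$
is finite over $k$. The fibre of $E_Z$ over $x$ is a $\Gamma$-torsor. Since all
$a_i(x)$ vanish, (\ref{primitive}) shows that $F$ is constant on it, and that
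its value is a $G_{k'}$-invariant element of $C(1)$. This value is zero by
(H1). Now $F$ is a uniform limit of functions of finite level that are defined
over finite extensions of $k$. The supremum of such a function over $E_Z$ is
attained above one of these points $x$. Hence $F = 0$ on $E_Z$.

Choose generators $f_j$ of the ideal of $Z\cap V$, and let $V(\delta)$ be the
affinoid on which all $|f_j| \le \delta$. The direct limit of the rings
$\O(V(\delta))$ is henselian along $Z$. So for each $m$, the section $s$ modulo
$p^m$ extends over $V(\delta)$ for small $\delta$, and two extensions agree for
smaller $\delta$. The inverse images in $E$ of these extensions form a filtered
family of quasi-compact open sets with intersection $E_Z$. By compactness of
the constructible topology, one of them lies in the open set
$|\tau F| \le |p|^2$. Denote it by $E'$, and its image $V(\delta)$ by $V'$. We
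may assume that $m \ge m_0$, that $|\tau a_i| \le |p|^2$ on $V'$, and that all
zeros of $\theta$ in $V'$ lie on $Z$.

The space $E'$ is a $G$-stable $p^mT$-torsor over $V'_{\infty,C}$. By
(\ref{primitive}), the function
$$
e = \exp(\tau F)
$$
on $E'_\KK$ is $\cG$-invariant and transforms by $\chi$ under $p^mT$. It
therefore defines a $\cG$-invariant generator of $\cL$ over $V'_{\infty,\KK}$.
Lemma~\ref{toric} applies, with $b_i = -\tau a_i$, to every rational subset of
$V'_\KK$. The group $\cG$ acts on $\Hom(\Gamma,\Q_p)$ through $\e^{-1}$, so the
elements $-\tau\gamma_i$ are invariant. In this basis, the complex of the lemma
is the base change to $\KK$ of the Koszul complex of $a_1,\dots,a_d$ on $V'$,
with $\cG$ acting through $\KK$. Thus on $V'_\KK$ the sheaf $\cH^j$ is
equivariantly isomorphic to the base change of the $j$th cohomology sheaf of
$(\Omega_{V'}^\bullet,\theta\wedge)$.

It remains to glue. Finitely many such $V'$ cover $Z$. Every Banach space $M$
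over $k$ has an orthonormal basis for an equivalent norm, and $\KK^\cG = k$.
Hence $(M\widehat{\otimes}_k\KK)^\cG = M$. It follows that the equivariant
transition isomorphisms on the intersections of the $V'_\KK$ are defined over
$k$. They give a coherent analytic sheaf supported on $Z$, which is algebraic
because $Z$ is proper. This is $\cM_Z^j$. \qed

\section{Proof of Theorem~\ref{main}}
\label{proof:main}

Two surjections $X \to Y$ with the same effect on $H^0(A,\Omega^1)$ differ by a
translation that preserves $Y$, and so are equal. This proves uniqueness, also
over $\kbar$. By Galois descent, it suffices to construct $f$ over $\kbar$, and
we may enlarge $k$ freely. We assume that $n = \dim Y > 0$, that $A$ is an
abelian variety, and that $X$ has an Albanese map $b : X \to B$ to an abelian
variety. Put $d = \dim X$.

The homomorphism of fundamental groups induces an equivariant map
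$\alpha : T_pB \to T_pA$. Applying the functor $D_\dR/\mathrm{Fil}^0$ to it
gives a $k$-linear map
$$
d\alpha : \Lie B \to \Lie A.
$$
By the Hodge--Tate decomposition, two equivariant maps $T_pB\to T_pA$ have the
same effect on Lie algebras if and only if they have the same effect on
one-forms.

\subsection{General one-forms}
Let $\Theta$ be the affine space of invariant one-forms on $A$. By (\ref{ht}),
each $\theta \in \Theta(k)$ corresponds to an equivariant map
$\lambda_\theta : T_pA \to C(1)$. Let $T_0$ be the intersection of the kernels
of these maps, and put $T = T_pA/T_0$. This module does not change when $k$ is
enlarged.

\begin{lemma}
After enlarging $k$, there is a non-empty open subset $\cU$ of $\Theta(k)$ such
that $\lambda_\theta$ is injective on $T$ for all $\theta \in \cU$.
\end{lemma}

\begin{proof}
Define $\lambda_\theta$ for $\theta \in \Theta(C)$ by linearity. Injectivity on
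$T$ is an open condition on $\theta$, because $T - pT$ is compact. Let
$\omega_i$ be a basis of $\Theta(k)$. The values of the $\lambda_{\omega_i}$
generate a finitely generated extension of $k$, over which $C$ has infinite
degree. If the $c_i \in C$ are linearly independent over this extension, then
$\theta = \sum c_i\omega_i$ satisfies the condition. Finally, $\Theta(\kbar)$
is dense in $\Theta(C)$.
\end{proof}

Let $\Yt$ be the $T$-torsor on $Y$ obtained from the tower of multiplications
by $p^m$ on $A$, and put $\Xt = \phi^*\Yt$. For $\theta \in \cU$, the pair
$(T,\lambda_\theta)$ is a period lattice. The corresponding forms of $\Yt$ and
$\Xt$ are $\theta|_{Y^\sm}$ and $\phi^*\theta$. Call a pair
$(x,y) \in (X\times Y)(\kbar)$ {\it matched} if $\Xt_x \cong \Yt_y$ over a
finite extension of $k$. This notion does not depend on $\theta$. Define
$$
\ell(x,y) = d\alpha(\log_B b(x)) - \log_A y \ \in\ \Lie A\otimes_k\kbar.
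$$
The function $\ell$ is locally analytic. Its differential $\eta$ is an
algebraic one-form with values in $\Lie A$, pulled back from an invariant form
on $B\times A$.

\begin{lemma}
\label{logs}
The function $\ell$ takes the same value $\ell_0$ on all matched pairs.
\end{lemma}

\begin{proof}
Write $\kappa$ for the Kummer maps of $A$ and $B$. The torsor $\Xt$ has the
same geometric monodromy as the torsor induced through $b$ and $\alpha$ by the
tower of $B$. So the two differ by a torsor over $k$. If $(x,y)$ and $(x',y')$
are matched, it follows that
$$
\alpha\kappa\big(b(x) - b(x')\big) - \kappa(y - y')
$$
vanishes in $H^1(k',T)$ for some finite extension $k'$. Now apply
Proposition~\ref{kummer}.
\end{proof}

\subsection{The correspondence}
Let $\cC \subseteq \Theta\times Y^\sm$ be the conormal bundle, whose fibre over
$\theta$ is the zero scheme of $\theta|_{Y^\sm}$. It is irreducible of
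dimension $\dim A$, and it dominates $\Theta$ by Proposition~\ref{gauss}.
Consider the reduced scheme
$$
I = \{(\theta,x,y) : (\theta,y) \in \cC \text{ and } (\phi^*\theta)(x) = 0\}.
$$
Restrict $\cC$ and $I$ to a dense Zariski open set $\Theta^\circ$ with the
following properties:
\begin{enumerate}
\item $\cC$ is finite \'etale over $\Theta^\circ$;
\item each irreducible component $I_j$ of $I$ dominates $\Theta^\circ$, with
fibres of pure dimension $e_j$;
\item the open set $I_j^\circ$ on which $I_j$ is smooth over $\Theta^\circ$ and
meets no other component is dense in each fibre of $I_j$.
\end{enumerate}
Shrink $\cU$ so that it lies in $\Theta^\circ(k)$.

\begin{lemma}
There is an index $j$ with $e_j \ge d - n$ such that $\eta$ pulls back to zero
on $I_j^\circ$.
\end{lemma}

\begin{proof}
There are countably many finite extensions $k'$ of $k$ in $\kbar$. For each of
them, and each $j$ with $e_j \ge d-n$, cover $I_j^\circ(k')$ by countably many
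polydiscs with coordinates $(\theta,z)$, on each of which $\ell - \ell_0$ is a
convergent power series.

Let $\theta \in \cU$. By (1), it has a non-degenerate zero $y$ on $Y^\sm$.
Proposition~\ref{matching} gives an irreducible component $D\times\{y\}$ of the
geometric fibre of $I$ over $\theta$, of dimension at least $d-n$, that
consists of matched pairs. By (2) and (3), it contains a non-empty open part of
the fibre of some $I_j^\circ$ with $e_j \ge d-n$. So by Lemma~\ref{logs}, one
of our power series vanishes identically in $z$ at this value of $\theta$.

For a non-zero series, the set of $\theta \in \Theta(k)$ at which this happens
is closed and nowhere dense. By Baire's theorem, countably many such sets
cannot cover $\cU$. Hence one of the series is zero. Then $\eta$ vanishes on a
non-empty open subset of $I_j^\circ(k')$, and therefore on $I_j^\circ$.
\end{proof}

\subsection{The correspondence is a graph}
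We now work over $\kbar$. Let $R \subseteq \Xbar\times\Ybar$ be the closure of
the image of a geometric component of $I_j^\circ$. This component dominates
$\cC$, with fibres of dimension $e_j$ that embed in $\Xbar$. So $R$ dominates
$\Ybar$ and
$$
\dim R \ge n + e_j \ge d.
$$
The form $\eta$ vanishes on $R^\sm$. This says that the differential of
$R^\sm \to \Abar$ is the composite of the differential of $R^\sm \to \Bbar$
with $d\alpha$. Hence $R^\sm \to \Xbar$ has injective differential. It follows
that $\dim R = d$ and that $R \to \Xbar$ is surjective and generically finite.

Let $H \subseteq \Bbar\times\Abar$ be the abelian subvariety generated by the
differences of points in the image of $R$. Invariant forms that vanish on
$R^\sm$ vanish on $H$, so $\Lie H$ lies in the graph of $d\alpha$. In
particular, $S = H \cap (0\times\Abar)$ is finite. Two points of $R$ over the
same point of $\Xbar$ differ by an element of $S$. If $R \to \Xbar$ had degree
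greater than one, then $R\cap(R+t)$ would dominate $\Xbar$ for some non-zero
$t \in S$. This would give $R + t = R$ and so $\Ybar + t = \Ybar$, contrary to
hypothesis.

Thus $R$ is the graph of a dominant rational map $f$ from $\Xbar$ to $\Ybar$.
It is a morphism, because $X$ is smooth and $Y$ lies in an abelian variety.
Since $\eta$ vanishes on its graph, the homomorphism $\Bbar \to \Abar$ that it
induces has derivative $d\alpha$. So $f^* = \phi^*$ on one-forms. \qed

\section{Other Ground Fields}
\label{other}

\subsection{Specialization}
\label{specialization}
Suppose that $k$ is sub-$p$-adic. Choose a finitely generated subfield $k_0$
over which the varieties under consideration are defined.

\begin{lemma}
There are a finite extension $k_1$ of $\Q_p$, an embedding
$\kbar_0 \to \kbar_1$ that takes $k_0$ into $k_1$, and a continuous
homomorphism $G_{k_1} \to G_k$ over $G_{k_0}$.
\end{lemma}

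\begin{proof}
Embed $k$ in the function field of a smooth connected $\Q_p$-scheme $S$ of
finite type, and choose $k_1$ with $S(k_1)$ non-empty. Since $k_0$ is
countable, Baire's theorem gives a point of $S(k_1)$ at which all elements of
$k_0$ are regular. The completed local ring $k_1[[t_1,\dots,t_m]]$ of $S_{k_1}$
at this point contains $k_0$, and reduction embeds $k_0$ in $k_1$. The fraction
field of this ring contains $k$. It is contained in an iterated Puiseux series
field $k_2$ over $k_1$, and $G_{k_2} = G_{k_1}$. This gives $G_{k_1} \to G_k$.
The fundamental group of $\Spec k_1[[t_1,\dots,t_m]]$ is $G_{k_1}$, so the two
maps from $G_{k_1}$ to $G_{k_0}$ agree for a suitable embedding of $\kbar_0$.
\end{proof}

Geometric fundamental groups and cohomology do not change under extension of
algebraically closed fields. So a cohomological morphism over $k$ can be pulled
back along $G_{k_1} \to G_k$ to one over $k_1$, to which Theorem~\ref{main}
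applies. The resulting surjection is determined by a homomorphism of abelian
varieties, and this is defined over $\kbar_0$. The surjection is therefore
fixed by $\Aut(\kbar_1/\kbar_0)$, and is itself defined over $\kbar_0$. This
proves:

\begin{corollary}
\label{geometric}
Let $k$ be sub-$p$-adic, and let $X$, $Y$ and $A$ be as in Theorem~\ref{main}.
If there is a dominant map $X_\et \to Y_\et$, then there is a surjective
morphism $\Xbar \to \Ybar$. It has the same effect on one-forms as the given
map, after specialization to $k_1$. \qed
\end{corollary}

\subsection{Proof of Theorem~\ref{fingen}}
Let $B$ be the Albanese variety of $X$, and let $\alpha$ be the map on Tate
modules induced by $\phi$. By Faltings' theorem on Tate modules over finitely
generated fields \cite[Ch.~VI]{faltings-wuestholz},
$\alpha \in \Hom(\Bbar,\Abar)\otimes\Q_p$.

Consider the embeddings $v : \kbar \to \Qbar_p$ that take $k$ into a finite
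extension of $\Q_p$. Every embedding of $\Qbar$ extends to one. For each $v$,
Theorem~\ref{main} gives a surjection $f_v$, which is defined over $\kbar$ as
above. The homomorphism $\beta_v : \Bbar\to\Abar$ that it induces has the same
effect as $\alpha$ on $\Lie\Bbar\otimes_v\Qbar_p$. It is enough to prove that
$\alpha = \beta_v$. Indeed, $f_v$ is then the only surjection that induces
$\alpha$, and so is defined over $k$.

Let $q : \Abar \to A_1$ be a simple quotient. Let $F$ be the centre of
$\End(A_1)\otimes\Q$, and $\Sigma$ the set of embeddings $F \to \Qbar$ that
occur in $\Lie A_1$. Put $N = \Hom(\Bbar,A_1)\otimes\Q$, and decompose
$$
N\otimes_\Q\Qbar_p = \bigoplus_{s : F \to \Qbar_p} N_s.
$$
Each map $N \to N_s$ is injective. If $s \in v\Sigma$, then $N_s$ acts
faithfully on Lie algebras, because $\End(A_1)_\Q\otimes_{F,s}\Qbar_p$ is a
simple algebra that acts on a non-zero summand of $\Lie A_1\otimes_v\Qbar_p$.
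So $q\alpha$ and $q\beta_v$ have the same component in $N_s$ for all
$s \in v\Sigma$. In particular, $q\beta_v = q\beta_w$ whenever $v\Sigma$ meets
$w\Sigma$.

By the Hodge decomposition, $\Sigma$ contains at least half of the embeddings
of $F$. So two of the sets $v\Sigma$ are disjoint only if they are
complementary, and any third one then meets both. The sets $v\Sigma$ cover all
embeddings. Hence $q\alpha = q\beta_v$, unless there are exactly two such sets
and they are complementary.

In the remaining case, the two sets are the fibres of restriction to a
quadratic subfield of $F$. This subfield acts on $\Lie A_1$ through a single
embedding, so $A_1$ is isogenous to a power of a CM elliptic curve. Being
simple, it is a CM elliptic curve, with CM field $F$. By hypothesis
$F\otimes\Q_p$ is a field. So $N\otimes\Q_p \to N_s$ is injective, and again
$q\alpha = q\beta_v$. As $q$ is arbitrary, $\alpha = \beta_v$. \qed

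\subsection{Proof of Theorem~\ref{pione}}
Specialize as in Paragraph~\ref{specialization}. Let $Y_U \to \Ybar$ be a
member of the given cofinal family, with group $Q = \pi_1(\Ybar)/U$. Let
$X_U \to \Xbar$ be the $Q$-torsor obtained from it through $\phi$. Then $\phi$
induces a $Q$-equivariant map from the one-forms on $Y_U$ to those on $X_U$,
compatibly with changes of $U$.

Apply Corollary~\ref{geometric} to each component of $X_U$ and the Albanese
image of $Y_U$. We obtain a rational map $f_U : X_U \dashrightarrow Y_U$,
dominant on each component, that induces this map on forms. It is unique, so
the $f_U$ are equivariant and compatible with one another. They descend to a
dominant rational map $f : \Xbar \dashrightarrow \Ybar$, together with
isomorphisms of torsors $X_U \cong f^*Y_U$. Hence $f$ and $\phi$ induce
conjugate homomorphisms $\pi_1(\Xbar) \to \pi_1(\Ybar)$.

Any dominant rational map with this last property has a lift
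$X_U \dashrightarrow Y_U$ that agrees with $f_U$ on $H^1(Y_U,\Q_p)$, and hence
on one-forms. So the property characterizes $f$. The Galois conjugates of $f$
share it, because $\phi$ is defined on $\pi_1(X)$. Therefore $f$ is defined
over $k$.

The group $Q$ acts faithfully on $H^1(Y_U,\Q_p)$. Indeed, an element of the
kernel acts on the Albanese variety by a translation that preserves the image
of $Y_U$. So it acts trivially on this image, and hence on $Y_U$. It follows
that open subgroups of $\pi_1(\Ybar)$ have trivial centralizer. Now conjugate
$f_*$ so that it agrees with $\phi$ on $\pi_1(\Xbar)$. For each
$g \in \pi_1(X)$, the element $f_*(g)^{-1}\phi(g)$ of $\pi_1(\Ybar)$
centralizes the open subgroup $f_*\pi_1(\Xbar)$. So $f_* = \phi$ on $\pi_1(X)$.

If $Y$ is a $K(\pi,1)$, an ample class comes from its fundamental group. So
$\Ybar$ contains no rational curve, and $f$ is a morphism. In this case
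homotopy classes of maps to $Y_\et$ over $BG_k$ are the same as
$\pi_1(\Ybar)$-conjugacy classes of homomorphisms over $G_k$, which gives the
last assertion. \qed

\subsection{Proof of Theorem~\ref{products}}
The pullback to $Y$ of the class of a point of $Y_i$ has non-zero product with
the $(n-1)$st power of an ample class. So it is not killed by $\phi^*$, and the
composite $X_\et \to Y_{i,\et}$ is dominant. By Theorem~\ref{pione}, it is
induced by a unique surjective $k$-morphism $g_i : X \to Y_i$. We have to show
that $g = (g_i)$ has image $Y$.

Embed the product of the $Y_i$ in the product of their Albanese torsors. A
translation that preserves $\Ybar$ preserves each $\Ybar_i$, and so is trivial.
Corollary~\ref{geometric} gives a surjection $f : \Xbar \to \Ybar$. Its $i$th
component and $g_i$ are surjections onto $\Ybar_i$ with the same effect on
one-forms. They are therefore equal, and $g = f$. \qed

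\appendix

\section{The Conormal Gauss Map}

The following result is due to Weissauer \cite{weissauer}. We use the notation
$\Theta$ and $\cC$ of Section~\ref{proof:main}.

\begin{proposition}
\label{gauss}
If the subvariety $Y$ of the abelian variety $A$ has finite stabilizer, then
$\cC \to \Theta$ is dominant.
\end{proposition}

\begin{proof}
We may work over the complex numbers. Let $S$ be the closure of the image, and
suppose that it has codimension $e > 0$. Let $\omega_i$ be a basis of $\Theta$,
with dual coordinates $\xi_i$. The form $\sum\xi_i\omega_i$ vanishes on $\cC$,
and hence so does $\sum d\xi_i\wedge\omega_i$. For general $\theta \in S$, the
map $\cC \to S$ is smooth along the fibre $\cC_\theta \subseteq Y$, which has
dimension $e$. It follows that every tangent space of $\cC_\theta$ equals the
annihilator $N_\theta \subseteq \Lie A$ of the tangent space of $S$ at
$\theta$.

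The abelian subvariety generated by a component of $\cC_\theta$ therefore has
Lie algebra $N_\theta$, and the component is dense in one of its translates.
The space $N_\theta$ varies algebraically, and $A$ has only countably many
abelian subvarieties. So this subvariety is a fixed $A'$ of dimension $e$. Then
$y + A' \subseteq Y$ for general $y \in Y$, and $A'$ lies in the stabilizer.
\end{proof}

\section{Kummer Classes and Logarithms}

Let $A$ be an abelian variety over a finite extension $k$ of $\Q_p$, and put
$V = T_pA\otimes\Q_p$. Bloch and Kato \cite[\S3, Ex.~3.10.1]{bloch-kato}
identify $\Lie A$ with $D_\dR(V)/\mathrm{Fil}^0$ and define a map
$$
\exp : D_\dR(V)/\mathrm{Fil}^0 \to H^1(k,V)
$$
that is functorial in the representation $V$. Its image consists of de~Rham
extensions, and the rational Kummer map is $\kappa = \exp\circ\log_A$. The
kernel of $\kappa$ is the finite group of torsion points of $A(k)$, so $\exp$
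is injective.

Let $V_0$ be the intersection of the kernels of the equivariant maps
$V \to C(1)$. It lies in the weight zero summand of $V\otimes C$, so its
Hodge--Tate weights are all zero.

\begin{proposition}
\label{kummer}
Let $\alpha : T_pB \to T_pA$ be equivariant, and let $x \in B(k)$ and
$y \in A(k)$. If $\alpha\kappa(x) - \kappa(y)$ vanishes in $H^1(k,V/V_0)$, then
$d\alpha(\log_B x) = \log_A y$.
\end{proposition}

\begin{proof}
Put $c = \alpha\kappa(x) - \kappa(y) \in H^1(k,V)$. By functoriality,
$c = \exp(d\alpha(\log_B x) - \log_A y)$, so we must show that $c = 0$. The
extension of $\Q_p$ by $V$ with class $c$ is de~Rham. By hypothesis, it
contains an extension of $\Q_p$ by $V_0$. The latter is Hodge--Tate with all
weights zero. By Sen's theorem \cite{sen}, inertia acts on such a
representation through a finite quotient. Restriction to a finite extension is
injective on $H^1(k,V)$, so we may assume that $c$ is unramified. The space of
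unramified classes has the same dimension as $V^G$, which is zero because the
torsion subgroup of $A(k)$ is finite.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ax}
J.~Ax, {\it Zeros of polynomials over local fields: the Galois action},
J. Algebra 15 (1970).

\bibitem{bloch-kato}
S.~Bloch, K.~Kato, {\it $L$-functions and Tamagawa numbers of motives}, The
Grothendieck Festschrift I, Birkh\"auser, 1990.

\bibitem{carlson}
M.~Carlson, {\it Elementary anabelian varieties are anabelian},
arXiv:2604.24898.

\bibitem{faltings:simpson}
G.~Faltings, {\it A $p$-adic Simpson correspondence}, Adv. Math. 198 (2005).

\bibitem{faltings-wuestholz}
G.~Faltings, G.~W\"ustholz et al., {\it Rational Points}, Vieweg, 1984.

\bibitem{fargues}
L.~Fargues, {\it Groupes analytiques rigides $p$-divisibles}, Math. Ann. 374
(2019).

\bibitem{fontaine}
J.-M.~Fontaine, {\it Formes diff\'erentielles et modules de Tate des
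vari\'et\'es ab\'eliennes sur les corps locaux}, Invent. Math. 65 (1982).

\bibitem{franecki-kapranov}
J.~Franecki, M.~Kapranov, {\it The Gauss map and a noncompact Riemann--Roch
formula for constructible sheaves on semiabelian varieties}, Duke Math. J. 104
(2000).

\bibitem{green-lazarsfeld}
M.~Green, R.~Lazarsfeld, {\it Deformation theory, generic vanishing theorems,
and some conjectures of Enriques, Catanese and Beauville}, Invent. Math. 90
(1987).

\bibitem{grothendieck}
A.~Grothendieck, {\it Letter to G.~Faltings}, Geometric Galois Actions 1,
Cambridge University Press, 1997.

\bibitem{heuer}
B.~Heuer, {\it Line bundles on rigid spaces in the $v$-topology},
arXiv:2012.07918.

\bibitem{hoshi}
Y.~Hoshi, {\it The Grothendieck conjecture for hyperbolic polycurves of lower
dimension}, J. Math. Sci. Univ. Tokyo 21 (2014).

\bibitem{hmw}
S.~Howe, J.~Morrow, P.~Wear, {\it The conjugate uniformization via
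$1$-motives}, arXiv:2208.10551.

\bibitem{imz}
A.~Iovita, J.~Morrow, A.~Zaharescu, {\it On $p$-adic uniformization of abelian
varieties with good reduction}, arXiv:2107.09165.

\bibitem{laumon}
G.~Laumon, {\it Transformation de Fourier, constantes d'\'equations
fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987).

\bibitem{mochizuki}
S.~Mochizuki, {\it The local pro-$p$ anabelian geometry of curves}, Invent.
Math. 138 (1999).

\bibitem{schmidt-stix}
A.~Schmidt, J.~Stix, {\it Anabelian geometry with \'etale homotopy types},
Ann. of Math. 184 (2016).

\bibitem{schneider-teitelbaum}
P.~Schneider, J.~Teitelbaum, {\it $p$-adic Fourier theory}, Doc. Math. 6
(2001).

\bibitem{scholze}
P.~Scholze, {\it $p$-adic Hodge theory for rigid-analytic varieties}, Forum
Math. Pi 1 (2013); corrigendum, ibid.\ 4 (2016).

\bibitem{scholze:survey}
P.~Scholze, {\it Perfectoid spaces: a survey}, Current Developments in
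Mathematics 2012, International Press, 2013.

\bibitem{sen}
S.~Sen, {\it Lie algebras of Galois groups arising from Hodge--Tate modules},
Ann. of Math. 97 (1973).

\bibitem{tate}
J.~Tate, {\it $p$-divisible groups}, Proceedings of a Conference on Local
Fields (Driebergen, 1966), Springer, 1967.

\bibitem{wang}
Q.~Wang, {\it A note on Hodge theoretic anabelian geometry}, arXiv:2603.05968.

\bibitem{weissauer}
R.~Weissauer, {\it On subvarieties of abelian varieties with degenerate Gauss
mapping}, arXiv:1110.0095.

\end{thebibliography}

\end{document}
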